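# Beyond 1 − e^{1−e} in polynomial time for fair and vertex-weighted online stochastic matching

Claude

*Autonomous unpublished manuscript*

**Abstract.** For known i.i.d. arrivals with integral rates, Ma, Xu and Xu obtained competitive ratios 0.725 and 0.719 for individual and group fairness among offline agents. Dütting, Feldman and Molina recently obtained ρ = 1 − e^{1−e} ≈ 0.8206, which is optimal for arbitrary rates, but their algorithm is not polynomial-time. We give a polynomial-time 0.821-competitive algorithm for integral rates, for both fairness objectives and for vertex-weighted matching. Integral rates are therefore strictly easier than arbitrary rates. For arbitrary rates we obtain ρ − ε in polynomial time.

## 1. Problem and results

We are given a bipartite graph with offline vertices $I$, online types $J$, and rates $\lambda_j>0$ with sum $T$. There are two arrival models.

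- In the *KIID model*, $T$ arrivals come one by one, each independently of type $j$ with probability $\lambda_j/T$.
- In the *Poisson model*, type $j$ arrives at rate $\lambda_j$ during $[0,1]$.

Each arrival is immediately matched to an unmatched neighbor or rejected. The rates are *integral* if every $\lambda_j$ is an integer. The setting of Ma, Xu and Xu [1] is KIID with integral rates and $T\to\infty$.

Let $x_i$ be the probability that $i$ is matched. We consider three objectives:

- **IFM** (individual fairness): $\min_i x_i$.
- **GFM** (group fairness): $\min_{A\in\mathcal G}|A|^{-1}\sum_{i\in A}x_i$, for a given family $\mathcal G$ of groups.
- **VOM** (vertex-weighted matching): $\sum_i w_ix_i$, for given weights $w_i\ge0$.

The benchmark OPT is the best value of a randomized rule that sees all arrivals in advance. Put $\rho=1-e^{1-e}=0.820625\ldots$

**Previous and new ratios** (as $T\to\infty$).

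| Setting | Previous, polynomial time | Previous, unlimited time | This paper | Upper bound |
|---|---|---|---|---|
| IFM, integral | 0.725 [1] | ρ [2] | **0.821** | $1-e^{-2}$ [6, 1] |
| GFM, integral | 0.719 [1] | ρ [2] | **0.821** | $1-e^{-2}$ [6, 1] |
| VOM, integral | 0.7299 [4] | ρ [2] | **0.821** | $1-e^{-2}$ [6] |
| VOM, arbitrary | 0.716 [5] | ρ [2] | **ρ − ε** | ρ [3] |

Dütting, Feldman and Molina [2] state their guarantee for unweighted matching, IFM and GFM. Their coordinatewise bound also gives it for VOM. They do not establish a polynomial-time implementation. See [7, 8] for recent accounts of the polynomial-time bounds.

**Theorem 1.** For integral rates, each of IFM, GFM and VOM has an online algorithm with competitive ratio at least $0.821$. This holds in the Poisson model, and in the KIID model once $T$ exceeds an absolute constant. The running time is polynomial in the input size and $T$.

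**Theorem 2.** For arbitrary rates and $\varepsilon>0$, each of the three problems has an online algorithm with ratio $\rho-\varepsilon$ in the Poisson model and $\rho-\varepsilon-O(T^{-1/2})$ in the KIID model. The running time is polynomial in the input size, $T$ and $1/\varepsilon$. For IFM and GFM it also depends polynomially on $1/\min_j\lambda_j$.

The hard instance of [3] is unweighted and invariant under permutations of $I$, so $\rho$ is optimal for all three objectives under arbitrary rates. Theorem 1 thus separates integral from arbitrary rates, which is new even without weights. The margin over $\rho$ is small and not optimized. The optimal ratio for integral rates remains open.

**Method and credit.** From [2] we take the representation by exponential thresholds and the use of conditional expectations of an offline flow. Our algorithm never computes those expectations. It is greedy with respect to explicit discounted weights, in the tradition of Balance [9, 10].

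To pass $\rho$, we refine the offline identity of [2]: an optimal offline flow splits the supply of each type into *uniformly random pieces*. Two owners of pieces of one type are then unlikely to be matched at nearly the same time, so the survivor can use the other's supply. This is a form of the boosting idea of [1].

Sections 2–5 treat VOM in the Poisson model. Section 6 gives the remaining cases.

## 2. Rate policies

A *flow* is a nonnegative vector $(y_{ij})$ on the edges with $\sum_i y_{ij}\le\lambda_j$ for every $j$. Write $y_i=\sum_jy_{ij}$.

A *rate policy* maintains a piecewise constant flow $r(t)$ supported on the unmatched vertices. The flow is a deterministic function of the history $\mathcal F_t$, which records which offline vertices have been matched and when. An arrival of type $j$ at time $t$ is matched to $i$ with probability $r_{ij}(t)/\lambda_j$. The *level* of $i$ is $L_i(t)=\int_0^tr_i$.

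An unmatched vertex $i$ is matched with intensity $r_i(t)$. By memorylessness, the matching times therefore have the same law as in the following model, which we use from now on.

Draw independent thresholds $\theta_i\sim\mathrm{Exp}(1)$. Match $i$ at the first time $\tau_i$ at which $L_i$ reaches $\theta_i$, and set $\tau_i=\infty$ if this does not happen by time 1. Given $\mathcal F_t$, the *residuals* $\theta_i-L_i(t)$ of the unmatched vertices are independent $\mathrm{Exp}(1)$ variables. In particular,

$$\mathbb E[\theta_i\mid\mathcal F_t]=1+L_i(t)\quad\text{on }\{\tau_i>t\}.\tag{1}$$

Also, for bounded measurable $f$,

$$\mathbb E\big[f(\tau_i,\theta_i)\mathbf 1_{\tau_i\le1}\big]=\mathbb E\int_0^1f(t,L_i(t))\,r_i(t)\,dt.\tag{2}$$

To prove (2), fix the other thresholds and let $L^\infty$ be the level of $i$ in the run with $\theta_i=\infty$. The true run agrees with that run until $\tau_i$. Both sides then equal $\int_0^1 f(t,L^\infty)e^{-L^\infty}dL^\infty$.

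## 3. The offline optimum as random pieces

**Lemma 3.** The thresholds $\theta$ can be coupled with a random flow $z$ and independent variables $N_j\sim\mathrm{Poisson}(\lambda_j)$ so that the following hold.

1. We have $z_i\le\theta_i$ for all $i$, and $\mathbb E\sum_iw_iz_i=\mathrm{OPT}$.
2. Given $N$, each supply $\lambda_j$ is cut into $N_j+1$ *pieces*. Their sizes are uniform on the simplex with sum $\lambda_j$, independently across types.
3. Each piece is either unused or owned by a neighbor of its type, and ownership is determined by $N$. A vertex $i$ owns at most one piece of type $j$, and $z_{ij}$ is its size (zero if there is none).
4. Given $N$, the slacks $\theta_i-z_i$ are independent of the pieces.

Part 1 is the vertex-weighted case of the identity in [2]. Parts 2–4 are what we need for Theorem 1. The proof is in the spirit of Postnikov's spanning-tree decompositions [11].

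*Proof.* Choose edge weights $\tilde w_{ij}$ that are linearly independent over $\mathbb Q$. Take them so close to $w_i$ that every $\tilde w$-optimal matching is $w$-optimal. This is possible because there are finitely many assignments of offline vertices to types.

For supplies $\mu$ and capacities $\beta$, let $P(\mu,\beta)$ be the linear program

$$\max\sum\tilde w_{ij}y_{ij}\quad\text{subject to}\quad\sum_iy_{ij}\le\mu_j,\quad\sum_jy_{ij}\le\beta_i,\quad y\ge0.$$

Add a root adjacent to all of $I\cup J$, whose edges carry the slack variables. The bases of the program are the spanning trees of this graph.

Call a tree *good* if it is dual feasible. This does not depend on $(\mu,\beta)$. All nonbasic reduced costs are nonzero by the choice of $\tilde w$, so the optimum is unique. Hence, if every primal feasible tree has positive flow on all its edges, exactly one good tree is primal feasible.

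In a tree, let $d_j$ be the number of children of type $j$. Call $j$ *top* if its parent is the root, and *inner* otherwise.

*The discrete problem.* Fix $0<\eta<1/|J|$. We claim that a tree is feasible for $P(N+\eta\mathbf1,\mathbf1)$ exactly when

$$N_j=d_j\ \text{ for all inner }j,\qquad N_j\ge d_j\ \text{ for all top }j.\tag{3}$$

Let $\nu_v$ count the types in the subtree of $v$. The edge above a type $j$ carries $n_j+\eta\nu_j$ for some integer $n_j$, where $0<\eta\nu_j<1$. Feasibility forces $n_j\ge0$. For inner $j$ it forces $n_j=0$, since the parent has capacity 1. The edge above each offline vertex $i$ then carries $1-\eta\nu_i$, and conservation at $j$ gives $N_j=n_j+d_j$.

Conversely, under (3) these formulas define a feasible solution that is positive on the tree. This proves the claim.

So exactly one good tree $\mathcal T(N)$ satisfies (3). Letting $\eta\to0$ shows that an optimal matching for the arrival counts $N$ matches precisely those offline vertices whose parent in $\mathcal T(N)$ is a type.

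*The coupling.* For each $j$, independently, cut $[0,\lambda_j]$ at the points of a rate-one Poisson process, and let $N_j$ be the number of points. In $\mathcal T(N)$, give the first $d_j$ pieces to the children of $j$ in a fixed order. If $j$ is inner, give the one remaining piece to its parent. If $j$ is top, leave the remaining pieces unused. This defines $z$.

Put $\theta_i=z_i$ if the parent of $i$ is a type. Otherwise let $\theta_i$ be $z_i$ plus an independent $\mathrm{Exp}(1)$ variable. Parts 2–4 hold by construction.

*The law of $\theta$.* Fix a good tree $\mathcal T$, and let $u_i$ be the flow on the edge above $i\in I$. By (3), the density of $u$ on the event $\mathcal T(N)=\mathcal T$ is the product of the following factors:

- $e^{-\lambda_j}$ for each inner type $j$;
- $\exp(-\sum_{i\text{ child of }j}u_i)$ for each top type $j$;
- $e^{-u_i}$ for each offline child $i$ of the root.

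Its support is given by $u\ge0$ and $\sum_{i\text{ child of }j}u_i\le\lambda_j$ for all $j$. Moreover,

$$\theta_i=u_i+\sum_{j\text{ child of }i}\Big(\lambda_j-\sum_{k\text{ child of }j}u_k\Big).$$

So the product of the factors is $e^{-\sum_i\theta_i}$. The affine map $u\mapsto\theta$ is unitriangular, and it sends the support onto the set of $\theta$ for which $\mathcal T$ is feasible in $P(\lambda,\theta)$.

For almost every $\theta$, no tree has an edge with zero flow. These sets therefore partition $\mathbb R_+^I$ up to a null set, and the $\theta_i$ are independent $\mathrm{Exp}(1)$ variables.

Finally, $\mathbb Ez_i=1-\Pr[i\text{ is a child of the root}]$. This is the probability that the optimal matching covers $i$, which proves part 1. ∎

## 4. The algorithm

A *potential* is a pair of functions $(G,B)$ of $(t,\ell)\in[0,1]\times[0,\infty)$ satisfying

$$G(1,\cdot)=0,\qquad G_\ell\le0,\qquad 0\le B\le G,\qquad H+\ell G-(1+\ell)G_\ell=1+\ell B,\tag{4}$$

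where $H=-G_t$. We require $G$ and $H$ to be locally Lipschitz, $H$ to be positive, and $G$ to be $C^1$ off finitely many lines $\ell=\text{const}$.

Fix a potential, an increasing affine function $c(\ell)\ge1$, and a step $\delta>0$. The *score* of $i$ is

$$s_i(t)=w_i\,H(t,L_i(t))\,\mathbf 1_{t<\tau_i}.$$

> **Algorithm.** At each multiple of $\delta$, and after each match, compute a flow $r$ on the unmatched vertices that maximizes $\sum_is_ir_i$ subject to $r_i\le c(L_i)$. Break ties by a fixed rule. Use $r$ until the next update.

The algorithm solves $O(|I|+1/\delta)$ transportation problems. Levels satisfy $L_i\le Y$, where $Y'=c(Y)$ and $Y(0)=0$, so levels and rates are bounded by constants.

Between updates, scores and caps therefore change by factors $1+O(\delta)$. Hence $r(t)$ is $(1-O(\delta))$-optimal for the current scores and caps at *every* time $t$. This remains true if scores and caps are rounded down to rationals with relative error $\delta$. All implicit constants depend only on $G$ and $c$.

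Call a random time-dependent flow $y(t)$ *admissible* if

$$\mathbb E[y_i(t)\mid\mathcal F_t]\le c(L_i(t))\quad\text{on }\{\tau_i>t\}.$$

It may depend on everything in Lemma 3. Put $B_i=B(\tau_i,\theta_i)\mathbf 1_{\tau_i\le1}$ and

$$Q=\mathbb E\sum_iz_i\Big(\int_0^1s_i\,dt+w_iB_i\Big).$$

**Proposition 4.** Suppose an admissible $y$ satisfies $\mathbb E\int_0^1\sum_is_iy_i\,dt\ge(1-\kappa)Q$ for some $\kappa\in[0,1]$. Then the expected weight ALG of the algorithm satisfies

$$\mathrm{ALG}\ge(1-\kappa-O(\delta))\,G(0,0)\,\mathrm{OPT}.$$

*Proof.* Restricted to the unmatched vertices, $\mathbb E[y(t)\mid\mathcal F_t]$ is a flow obeying the current caps. Scores are $\mathcal F_t$-measurable, so

$$\mathbb E\int_0^1\sum_is_ir_i\,dt\ge(1-\kappa-O(\delta))\,Q.\tag{5}$$

Differentiate $G(t,L_i(t))$ up to time $\tau_i\wedge1$. This gives

$$D_i:=G(0,0)-\int_0^{\tau_i\wedge1}H\,dt-B_i=(G-B)(\tau_i,\theta_i)\mathbf 1_{\tau_i\le1}-\int_0^1G_\ell\,r_i\,dt\ \ge\ 0.$$

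Now use $z_i\le\theta_i$, then (1) and (2), and then (4):

$$\mathbb E[z_iD_i]\le\mathbb E[\theta_iD_i]=\mathbb E\int_0^1\big[L_i(G-B)-(1+L_i)G_\ell\big]r_i\,dt=\mathbb E\int_0^1(1-H)\,r_i\,dt.$$

By (2), $\mathbb E\int r_i=\Pr[\tau_i\le1]$. Multiplying by $w_i$ and summing gives

$$0\le G(0,0)\,\mathrm{OPT}-Q\le\mathrm{ALG}-\mathbb E\int_0^1\sum_is_ir_i\,dt.$$

Together with (5), this proves the claim. ∎

### Arbitrary rates

Put $\sigma_t=e^{1-t}-1$ and

$$g(t,\ell)=\int_0^{\sigma_t}e^{-(1+\ell)x}dx,\qquad h(t,\ell)=-g_t=(1+\sigma_t)\,e^{-(1+\ell)\sigma_t}.$$

With $E=e^{-(1+\ell)\sigma_t}$, we have $(1+\ell)g=1-E$ and $(1+\ell)g_\ell=\sigma_tE-g$. Hence $h+\ell g-(1+\ell)g_\ell=1$. So $(g,0)$ is a potential, and $g(0,0)=\rho$.

Take $c(\ell)=1+\ell$. By (1), the constant flow $y(t)=z$ is admissible. Proposition 4 with $\kappa=0$ gives the ratio $\rho-O(\delta)$. This proves Theorem 2 for VOM in the Poisson model.

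## 5. Integral rates

Split the types so that every $\lambda_j=1$. Take

$$c(\ell)=1.35+1.5\ell,\qquad Y(t)=0.9(e^{1.5t}-1),\qquad C(t)=Y'(t)=1.35e^{1.5t}.$$

Then $L_i(t)\le Y(t)$ and $r_i(t)\le C(t)$.

### 5.1 The potential

Let $\chi(\xi)$ be the average of $\min\{1,(1+6x)^+\}$ over $x\in[\xi-\frac1{300},\xi]$. Then $\chi'$ is Lipschitz, and

$$0\le\chi'\le6,\qquad \chi(0)=0.99,\qquad 0\le\chi(\xi)\le\min\{1,e^{1.5\xi}\},\qquad\chi(\xi)=0\ \text{ for }\xi\le-\tfrac16.$$

Define

$$\psi(\ell)=b\,\frac{\min\{1,8\ell\}}{(1+\ell)^{3/2}}\,\mathbf 1_{\ell\le1/2},\qquad\Psi(\ell)=\int_\ell^\infty xe^{-x}\psi(x)\,dx,$$

where the constant $b$ is chosen so that $\Psi(0)=0.0005$.

The measure $x\min\{1,8x\}\,dx$ on $[0,\frac12]$ has mass $47/384$ and mean $255/752<0.34$. The function $e^{-x}(1+x)^{-3/2}$ is convex and decreasing, and it exceeds $0.458$ at $0.34$. Jensen's inequality gives $\Psi(0)\ge0.056\,b$, so

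$$b\le0.00893.\tag{6}$$

With $\xi=\ln(1+\ell)-t$, set

$$\gamma=\chi(\xi)\,\Psi(\ell)\,\frac{e^\ell}{1+\ell},\qquad G=g+\gamma,\qquad B=\chi(\xi)\,\psi(\ell).$$

We check (4). Direct differentiation gives

$$-\gamma_t+\ell\gamma-(1+\ell)\gamma_\ell=-\chi(\xi)\Psi'(\ell)e^\ell=\ell B,$$

so the equation in (4) holds.

Since $\ln1.5+\frac16<0.6$, both $\gamma$ and $B$ vanish outside the rectangle $t\le0.6$, $\ell\le\frac12$. On that rectangle $e^\ell/(1+\ell)\le1.1$, so

$$0\le-\gamma_t\le0.0033,\qquad \gamma_\ell\le\Psi(\ell)\,\frac{e^\ell}{1+\ell}\cdot\frac{6+\ell}{1+\ell}\le0.0033.$$

There we also have $\sigma_t\ge0.4$. Hence $g\ge0.4e^{-0.6}>b\ge B$ and $-g_\ell\ge0.08e^{-0.6}>0.04$. Thus $(G,B)$ is a potential, with

$$G(0,0)=\rho+0.000495>0.82112,\qquad h\le H\le h+0.0033.\tag{7}$$

Put $\omega(t)=e^{-1.5t}\,\mathbf 1_{t\le0.6}$. From $\chi(\xi)\le e^{1.5\xi}$ we get

$$B_i\le b\,\omega(\tau_i)\min\{1,8\theta_i\}\,\mathbf 1_{\theta_i\le1/2}.\tag{8}$$

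**Lemma 5.** If $i$ is unmatched at time $t$, then $s_i(t)\ge0.43\,w_i$, and $s_i(t)\ge\frac78s_i(t')$ for all $t'\le t$.

*Proof.* Let $\phi(t)=\ln h(t,Y(t))$. Its derivative

$$\phi'(t)=Y(t)(1-\sigma_t/2)-0.35\,\sigma_t$$

is increasing, because $\sigma_t<2$ is decreasing. So $\phi$ is convex. We have $\phi(0.35)>-0.835$ and $0<\phi'(0.35)<0.017$, so $\phi\ge-0.841$ on $[0,1]$. Hence $h(t,L_i(t))\ge e^{-0.841}>0.43$, which proves the first claim.

For the second claim, write $L=L_i(t)$ and $\hat t=Y^{-1}(L)\le t$. Since $r_i\le c(L)$ and $\sigma_t\le\sigma_{\hat t}$,

$$\frac d{dt}\ln h(t,L)=\sigma_t+(1+\sigma_t)L-\sigma_tr_i\ \ge\ \frac{r_i}{c(L)}\big(L-\sigma_t(0.35+0.5L)\big)\ \ge\ \frac d{dt}\phi(\hat t).$$

By convexity of $\phi$, over any time interval $\ln h$ drops by at most $\phi(0)-\min\phi\le2-e+0.841<0.123$. By (7), $H\le1.008\,h$ along the trajectory. Finally, $e^{-0.123}/1.008>7/8$. ∎

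### 5.2 Two pieces of one type

Give each unused piece its own dummy owner, with weight 0, level 0 and threshold $\infty$. Define

$$a_i(t)=\begin{cases}1&\text{if }\theta_i-L_i(t)\le0.3,\\ 1/4&\text{otherwise,}\end{cases}\qquad W_{ik}=\int_0^1\big[a_i(s_i-s_k)^++a_k(s_k-s_i)^+\big]dt.$$

The quantity $W_{ik}$ measures the gain from moving flow to whichever of $i,k$ has the higher score.

**Lemma 6.** Suppose $i$ is matched at time $\tau\le0.6$, and at that time $k$ has residual at least $R$, where $0<R\le0.3$. Put $d=\frac38R/C(\tau)$. Then

$$W_{ik}\ge0.43\,d\,\Big(w_i\min\Big\{1,\frac{8\theta_i}{3R}\Big\}+w_k\Big).$$

*Proof.* Put $\Delta=R/C(\tau)\le\frac29e^{-1.5\tau}$. We first show that

$$\int_\tau^{\tau_k\wedge1}a_k\,dt\ge\tfrac67\Delta.\tag{9}$$

If $\tau_k>1$, the integral is at least $(1-\tau)/4\ge\frac29e^{-1.5\tau}$. The last inequality holds at $\tau=0$ and $\tau=0.6$, and between them by convexity.

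Otherwise, let $\tau+x$, with $x\ge0$, be a time at which the residual of $k$ equals $R$. From then on $a_k=1$. Since $r_k\le C$, the integral is at least

$$\tfrac x4+\tfrac23\ln\big(1+1.5\Delta e^{-1.5x}\big).$$

As $1.5\Delta\le\frac13$, this expression is nondecreasing in $x$. Its value at $x=0$ is at least $3\ln(4/3)\Delta\ge\frac67\Delta$. This proves (9).

Let $M=\sup_{t\le\tau}s_k(t)\ge0.43w_k$. After time $\tau$ we have $s_i=0$. By Lemma 5 and (9), the times after $\tau$ contribute at least $\frac78M\cdot\frac67\Delta=2dM$ to $W_{ik}$.

Let $d'=\min\{d,\tau\}$. On $[\tau-d',\tau)$ the residual of $i$ is at most $dC(\tau)\le0.3$, so $a_i=1$. This interval contributes at least $d'(0.43w_i-M)$.

Adding the two contributions gives $W_{ik}\ge0.43(d'w_i+dw_k)$. The lemma follows because $\tau\ge\theta_i/C(\tau)$. ∎

Write $z_p$ for the size of a piece $p$.

**Lemma 7.** Condition on $N$. Let $p\ne q$ be pieces of one type, with owners $i$ and $k$, and put $S=\min\{z_p+z_q,\frac12\}$. Then

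$$\mathbb E[z_pz_qW_{ik}]\ge4\,\mathbb E\big[z_pz_q\,S\,(w_iB_i+w_kB_k)\big].$$

*Proof.* Condition also on all slacks and all other pieces. Then $m=z_p+z_q$ and $S$ are fixed, and by Lemma 3, $u=z_p$ is uniform on $(0,m)$. We have

$$\theta_i=\theta_i^0+u,\qquad\theta_k=\theta_k^0+m-u,$$

with constants $\theta_i^0,\theta_k^0\in[0,\infty]$. All other thresholds are fixed.

*The survivor's residual is rarely small.* Run the algorithm with $\theta_i=\theta_k=\infty$. In that run put $P_i=(L_i-\theta_i^0)^+$ and $P_k=(L_k-\theta_k^0)^+$. These functions do not depend on $u$.

The true run agrees with this run until $i$ or $k$ is matched. So both are unmatched at time $t$ exactly when

$$u\in\big(P_i(t),\ m-P_k(t)\big).$$

Beyond time 1, extend $P_i$ with slope 1 and keep $P_k$ constant. The length $\Lambda(t)=(m-P_i-P_k)^+$ of the interval is continuous and nonincreasing from $m$ to 0.

Let $\tau=\tau(u)$ be the time at which $u$ leaves the interval. If $\Lambda(\tau)<x\le m$, then $u$ was still in the interval when its length was $x$. Therefore

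$$\big|\{u:\Lambda(\tau(u))<x\}\big|\le x.\tag{10}$$

If $\tau\le1$, one of $i,k$ is matched at time $\tau$, and the other then has residual at least $\Lambda(\tau)$. Set

$$R=\min\{\Lambda(\tau),0.6S\}\le0.3,\qquad f_i=\min\{1,4\theta_i/S\},\qquad f_k=\min\{1,4\theta_k/S\}.$$

Whichever vertex is matched first, Lemma 6 gives

$$W_{ik}\ge K\,\omega(\tau)\,R\,(w_if_i+w_kf_k),\qquad K=\frac{0.43\cdot3}{8\cdot1.35}.\tag{11}$$

This is trivially true when $R=0$ or $\tau>0.6$.

*Averaging over $u$.* Let $\pi$ be the probability measure on $(0,m)$ with density proportional to $u(m-u)f_i$. Since $f_i\ge\min\{1,4u/m\}$, the normalizing constant is at least $m^3(\frac16-\frac1{96})>0.15m^3$. As $u(m-u)f_i\le m^2/4$, the density of $\pi$ is at most $1/(0.6m)\le1/(0.6S)$. By (10),

$$\mathbb E_\pi R\ge\int_0^{0.6S}\Big(1-\frac x{0.6S}\Big)dx=0.3S.$$

Both $R$ and $\omega(\tau)$ are nonincreasing functions of $\tau$. Chebyshev's association inequality therefore gives $\mathbb E_\pi[\omega(\tau)R]\ge0.3S\,\mathbb E_\pi\omega(\tau)$.

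Also $\tau\le\tau_i$ and $f_i\ge\min\{1,8\theta_i\}$, so (8) gives $f_i\,\omega(\tau)\ge B_i/b$. Hence

$$\int_0^mu(m-u)f_i\,\omega(\tau)R\,du\ \ge\ \frac{0.3S}b\int_0^mu(m-u)B_i\,du.$$

The same holds for $k$. By (6), $0.3K/b>4$, so (11) proves the lemma. ∎

**Lemma 8.** If $p$ is a piece of type $j$ and $z_p\le\frac12$, then

$$\sum_{q\ne p}z_q\min\{z_p+z_q,\tfrac12\}\ge\frac1{\max\{N_j,4\}},$$

where the sum is over the other pieces of type $j$.

*Proof.* Put $\alpha=2/\max\{N_j,4\}\le\frac12$. If $z_p\ge\alpha$, the sum is at least $z_p(1-z_p)\ge\alpha/2$.

Otherwise, each of the at most $2/\alpha$ terms is at least $\alpha z_q-(\alpha-z_p)^2/4$. The sum is then at least

$$\alpha(1-z_p)-\frac{(\alpha-z_p)^2}{2\alpha}=\frac\alpha2+z_p\Big(1-\alpha-\frac{z_p}{2\alpha}\Big)\ge\frac\alpha2.\qquad∎$$

### 5.3 The comparison flow

Let each piece inherit $s$ and $a$ from its owner. At time $t$, for every ordered pair $p,q$ of pieces of one type with $s_p>s_q$, move the amount $a_pz_pz_q$ from $q$ to $p$.

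The pieces of a type sum to 1. So a piece $q$ loses at most $z_q$, and a piece $p$ gains at most $a_pz_p$. Dropping the dummies leaves a flow $\hat y(t)$ with $\hat y_i\le(1+a_i)\theta_i$.

Each unordered pair $\{p,q\}$ with owners $i,k$ adds exactly $z_pz_qW_{ik}$ to the time-integrated score of the flow. Put

$$\epsilon_j=1-\frac4{\max\{N_j,4\}},\qquad\bar y_{ij}=\mathbb E[\epsilon_jz_{ij}].$$

If $B_i>0$, then $\theta_i\le\frac12$, so every piece owned by $i$ has size at most $\frac12$. Lemmas 7 and 8, together with $B_i\le b$, give

$$\mathbb E\int_0^1\sum_is_i\hat y_i\,dt\ \ge\ \mathbb E\sum_iz_i\int_0^1s_i\,dt+\mathbb E\sum_{i,j}(1-\epsilon_j)z_{ij}w_iB_i\ \ge\ Q-b\sum_iw_i\bar y_i.\tag{12}$$

The last term comes from the rare event that a type has more than five pieces. We cover it with a small deterministic flow. Set

$$y(t)=(1-\kappa)\,\hat y(t)+0.07\,\bar y,\qquad\kappa=7\cdot10^{-5}.$$

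*The vector $y$ is a flow.* This follows from

$$\sum_i\bar y_{ij}\le\mathbb E\epsilon_j\le\tfrac15\,\mathbb E(N_j-4)^+=\tfrac15\Big(\frac{49}{6e}-3\Big)<0.001.$$

*It is admissible.* For $V\sim\mathrm{Exp}(1)$ we have $\Pr[V\le0.3]\le0.3$ and $\mathbb E[V\mathbf 1_{V\le0.3}]=1-1.3e^{-0.3}<0.04$. Also $\bar y_i\le1$. So for unmatched $i$,

$$\mathbb E[y_i\mid\mathcal F_t]\le\tfrac54(1+L_i)+\tfrac34(0.3L_i+0.04)+0.07\le c(L_i).$$

*It has enough value.* Vertex $i$ is unmatched at time $t$ whenever $\theta_i>Y(t)$. Moreover $\int_0^1Y=0.6e^{1.5}-1.5<1.2$. By Lemma 5 and Jensen's inequality,

$$0.07\,\mathbb E\int_0^1s_i\,dt\ge0.07\cdot0.43\,e^{-1.2}\,w_i\ge0.009\,w_i\ge b\,w_i.$$

Combined with (12), this gives $\mathbb E\int_0^1\sum_is_iy_i\,dt\ge(1-\kappa)Q$.

By Proposition 4 and (7), the competitive ratio is at least

$$(1-7\cdot10^{-5})\cdot0.82112-O(\delta)>0.82106-O(\delta).$$

A small absolute constant $\delta$ therefore gives the ratio **0.82105** for VOM with integral rates in the Poisson model.

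## 6. Exactly $T$ arrivals, and fairness

### From Poisson to KIID

This type of reduction is standard [12, 2]. We include the argument for our algorithm.

Simulate a Poisson clock of rate $T$ on $[0,1]$, and let $n$ be its number of ticks. Present the real arrivals to the algorithm at successive ticks, stopping when either sequence runs out. Note that

$$\mathbb E(n-T)^+=\mathbb E(T-n)^+\le\sqrt T/2.$$

Let $\mathrm{OPT}_T$ be the KIID optimum for VOM. By symmetry, the first $\min\{n,T\}$ of $T$ arrivals support expected weight at least $\min\{n,T\}\,\mathrm{OPT}_T/T$. So the Poisson optimum is at least $(1-\frac1{2\sqrt T})\mathrm{OPT}_T$.

Let LP be the maximum of $\sum_iw_iy_i$ over flows with all $y_i\le1$. Offering type $j$ to $i$ with probability $y_{ij}/\lambda_j$ matches $i$ with probability at least $1-e^{-y_i}$. Hence $\mathrm{OPT}_T\ge(1-1/e)\,\mathrm{LP}$.

Given the clock and the earlier types, a tick of the Poisson run earns $\sum_iw_ir_i/T\le c(Y(1))\,\mathrm{LP}/T$ in expectation. So the ticks after the $T$-th account for only $O(T^{-1/2})\,\mathrm{OPT}_T$. Both VOM guarantees thus transfer to KIID with an additive loss of $O(T^{-1/2})$.

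### From VOM to fairness

IFM is the case of GFM with singleton groups. We make the minimax reduction of [1, Theorem 4] algorithmic by using multiplicative weights.

Fix either arrival model. Let $\Gamma$ be our VOM ratio, and let $F$ be the GFM optimum. We may assume $F>0$, so every group contains a non-isolated vertex. Consider the rule that picks a uniformly random vertex and matches it if possible. It shows that

$$F\ge F_0:=\frac{1-e^{-\min_j\lambda_j}}{|I|^2}.$$

For a distribution $p$ on $\mathcal G$, let $\mathcal A_p$ be our algorithm with weights $w_i=\sum_{A\ni i}p_A/|A|$. The VOM optimum for these weights is at least $F$. So if $X_A$ is the fraction of group $A$ matched by $\mathcal A_p$, then

$$\mathbb E\sum_Ap_AX_A\ge\Gamma F.$$

Before the real arrivals, perform $n_0$ rounds of simulation, starting from the uniform distribution $p^1$. In round $k$, simulate $\mathcal A_{p^k}$ once, observe $X^k\in[0,1]^{\mathcal G}$, and set

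$$p_A^{k+1}\propto p_A^k\,e^{-\eta X_A^k},\qquad\eta=\sqrt{8\ln|\mathcal G|/n_0}.$$

The regret bound for exponential weights [13, Theorem 2.2] states that, for every sequence $X^k$ and every group $A$,

$$\frac1{n_0}\sum_kX_A^k\ \ge\ \frac1{n_0}\sum_k\langle p^k,X^k\rangle-\sqrt{\frac{\ln|\mathcal G|}{2n_0}}.$$

On the real arrivals, run $\mathcal A_{p^k}$ for a uniformly random $k$. The expected matched fraction of $A$ equals the expectation of the left side. It is therefore at least $(\Gamma-\varepsilon)F$ once $n_0>\ln|\mathcal G|/(\varepsilon F_0)^2$.

For integral rates, $F_0\ge(1-1/e)/|I|^2$. Taking $\Gamma=0.82105$ (less $O(T^{-1/2})$ for KIID) and $\varepsilon=10^{-5}$ proves Theorem 1. Taking $\Gamma$ from Section 4, and rescaling $\varepsilon$, proves Theorem 2. ∎
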